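\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newcommand{\Can}{\mathrm{Can}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\LK}{\mathrm{LK}}
\newcommand{\RL}{\mathrm{Res(Lin)}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Win}{\mathrm{Win}}
\newcommand{\Rig}{\mathrm{Rig}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\title{The canonical pairs of Frege and Extended Frege systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pudl\'ak characterized the canonical and interpolation pairs of Frege systems of each constant depth by games played in several rounds on a tape. He asked for characterizations for unrestricted Frege systems and for $\RL$, resolution over linear equations modulo~2. We solve both problems. We extend his theorem to all depths, with reductions whose running time does not depend on the depth. The canonical pair of Frege systems is already captured by one fixed finite rule of play, used for $\log n$ rounds on a tape of length $n$. Games with two pebbles on trees capture Extended Frege, and games with affine maps capture both pairs of $\RL$. Finally, we show that a polynomial time algorithm for games of depth~2, that is, weak automatability of Resolution, would solve Learning with Errors in dimension $n$ in time $2^{O(\sqrt n\log n)}$.
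\end{abstract}

\section{Introduction}

A propositional proof system $P$ comes with two promise problems.
\begin{enumerate}
\item Given a CNF and a number $m$ in unary, tell the case that the CNF is satisfiable from the case that it has a $P$-refutation of size at most $m$.
\item Given a $P$-refutation of $\phi\wedge\psi$, where the CNFs $\phi$ and $\psi$ share no variable, tell the case that $\phi$ is satisfiable from the case that $\psi$ is.
\end{enumerate}
These are the \emph{canonical pair} \cite{Raz} and the \emph{interpolation pair} \cite{Pud03} of $P$. One would like to describe them without mentioning proofs. Beckmann, Pudl\'ak and Thapen \cite{BPT} did this for Resolution. Pudl\'ak \cite{Pud21} did it for each constant depth, using games in which a head sweeps a tape $k$ times under the control of two players. He proved that, for fixed $k$, the interpolation pair of the depth $k-1$ sequent calculus is equivalent to the problem of telling which player has a positional winning strategy. We know of no such description for a stronger system. The first two open problems of \cite{Pud21} ask for one for Frege systems and for $\RL$.

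Our main theorem, Theorem~\ref{main}, removes the restriction to constant depth. It covers Frege systems and every depth in between, provided that the size of a game includes the number of its positions. Pudl\'ak suggested this way of measuring size when he posed the problem. We then prove something stronger (Theorem~\ref{rule}). There is a \emph{single finite rule} such that the Frege pair is equivalent to the following question about a word $w$: who has a positional winning strategy when the game is played on $w$ for $\log|w|$ rounds? The logarithm is optimal unless the Frege pair can be separated in subexponential time.

The reduction from proofs to games differs from that of \cite{Pud21} and needs no deep inference calculus. The players only report values of their variables. The head evaluates formulas of the refutation on these reports until it finds a falsified clause, or a player who has given two values to one variable. The same idea gives exact characterizations for Extended Frege (Theorem~\ref{ef}) and for both pairs of $\RL$ (Theorem~\ref{lin}). It also shows that the Frege pair is quasipolynomially equivalent to a one-round game of multiplying matrices over $\F_2$.

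It was left open in \cite{Pud21} whether games of depth 2 can be solved in polynomial time. This is the question whether Resolution is weakly automatable \cite{AB,BPT}. Cryptographic evidence against weak automatability was known for Frege systems of sufficiently large constant depth and for stronger systems \cite{BDGMP,ACG}. In Section~\ref{s-lwe} we obtain such evidence for Resolution itself, from the assumed exponential hardness of Learning with Errors.

Several ingredients come from earlier work. Lemma~\ref{splice} is the hybrid argument of \cite{Pud21}. The formulas of Section~\ref{s-pfg} adapt the alternating formulas used there, which are related to the game induction principles of \cite{ST}. The search for an inconsistent player combines the Prover--Liar game \cite{PB} with the Karchmer--Wigderson game \cite{KW}. For total search problems, the theories associated with Frege and Extended Frege were characterized by local improvement principles in \cite{KNT,BB}. Further credits are given where they apply.

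Sections~\ref{s-basic} and~\ref{s-games} contain the definitions. The main theorem is proved in Sections~\ref{s-pfg} and~\ref{s-gfp}, and strengthened in Section~\ref{s-rule}. Sections~\ref{s-ef}--\ref{s-lwe} treat Extended Frege, $\RL$ and games of small depth. We do not solve the third problem of \cite{Pud21}, which asks for an unconditional lower bound; it is recalled at the end.

\section{Basic notions}\label{s-basic}

\subsection{Proof systems}

All systems refute CNFs with nonempty clauses, and all refutations are dag-like.

Formulas of the sequent calculus are built from literals by conjunctions and disjunctions of any positive arity. The \emph{depth} of a formula is its height, so literals have depth 0. By $\neg F$ we mean the De Morgan dual of $F$. A sequent is a finite set of formulas, read as a disjunction. The axioms are $\{p,\neg p\}$ for variables $p$ and, for $F=\bigwedge_{j\le m}F_j$,
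\[
\{F,\neg F_1,\dots,\neg F_m\}\qquad\text{and}\qquad\{\neg F,F_j\}.
\]
The only rule is cut with weakening: $\Gamma$ follows from $\Gamma_0\subseteq\Gamma\cup\{F\}$ and $\Gamma_1\subseteq\Gamma\cup\{\neg F\}$. We write $\LK_d$ for the restriction to formulas of depth at most $d$.

The usual introduction rules are cuts against these axioms, the axioms have short cut-free proofs, and nested connectives of one kind can be merged or split. So $\LK_d$ is the usual depth $d$ sequent calculus, up to a polynomial independent of $d$. In particular, $\LK_0$ is Resolution and $\LK_\infty$ is polynomially equivalent to Frege systems.

By a \emph{Frege refutation} we mean a derivation of $0$ from the clauses by a fixed finite complete set of sound rule schemas, over $0,1,\neg$ and binary $\wedge,\vee$. \emph{Extended Frege} (EF) also allows axioms $p\leftrightarrow F$ that define new variables.

\subsection{Disjoint NP pairs}

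The pair $\Can(P)$ consists of the set of $(\phi,1^m)$ with $\phi$ satisfiable and the set of $(\phi,1^m)$ such that $\phi$ has a $P$-refutation of size at most $m$. The pair $\Int(P)$ consists of triples $(\phi,\psi,\pi)$ as in the introduction. A triple is in the first set if $\phi$ is satisfiable, and in the second if $\psi$ is. A reduction from $(A,B)$ to $(C,D)$ maps $A$ into $C$ and $B$ into $D$. We write $\equiv$ for equivalence under polynomial time reductions. We use three known facts.
\begin{itemize}
\item[(F1)] $\Can(\LK_d)\equiv\Int(\LK_{d+1})$ for each fixed $d\ge0$ \cite[Proposition 1.4]{BPT}.
\item[(F2)] $\Can(P)\equiv\Int(P)$ when $P$ is Frege or EF \cite{Pud03}. This rests on the short proofs of their reflection principles \cite{Buss,Cook}.
\item[(F3)] A Frege refutation of size $s$ can be transformed in polynomial time into one whose formulas have height $O(\log s)$, the clauses being written as balanced disjunctions \cite{Rec}, \cite[Section 4.4]{Kra}.
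\end{itemize}

When we build a game from $(\phi,\psi,\pi)$, Player I \emph{owns} the variables and clauses of $\phi$, and Player II those of $\psi$. Any other variable that is not an extension variable belongs to Player I. A player is \emph{honest} if he fixes an assignment satisfying his formula and answers all questions according to it.

\section{Games}\label{s-games}

\subsection{Definition of games and positional strategies}

\begin{definition}
A \emph{game of depth $k$} has a tape of $n$ cells, finite sets $Q$ of states and $A$ of symbols, an initial word $w\in A^n$, an initial state $q_0$ and a set $W\subseteq Q$. A \emph{situation} is a tuple $(r,i,q,a)\in[k]\times[n]\times Q\times A$. An explicit table gives each situation an owner and a nonempty set of \emph{moves} $(q',a')\in Q\times A$.
\end{definition}

A play has $k$ rounds. The head starts in state $q_0$. It visits cells $1,\dots,n$ in odd rounds and cells $n,\dots,1$ in even rounds. If it enters cell $i$ in round $r$ in state $q$ and finds $a$ there, the owner of $(r,i,q,a)$ picks a move $(q',a')$. The head then writes $a'$ and leaves in state $q'$. Player I wins if the last state is in $W$, and Player II wins otherwise.

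A \emph{positional strategy} selects one move in each situation that the player owns. It is \emph{winning} if it wins against every behavior of the opponent.

In \cite{Pud21} there are two moves in each situation, the players alternate, and the state is the symbol last written. Our more liberal format is only a convenience. A cell can be replaced by a group of cells in which the move is spelled out in binary, the stored symbol being left at the end of the group where the head will re-enter.

Cell $i$ lies between the \emph{boundaries} $i-1$ and $i$. The head passes each of the boundaries $0,\dots,n$ once in every round. A \emph{crossing sequence} of length $r\ge1$ lists the states in which the head passes a given boundary in rounds $1,\dots,r$. A \emph{position} of length $r\ge0$ lists, for a given cell and these rounds, the triples (entry state, exit state, written symbol). Both kinds of objects carry the number of their boundary or cell.

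A position $h$ determines a list of states on each of its two boundaries, which we call its \emph{traces}. For nonempty $h$, let $\inn(h)$ be the trace on the side of the last entry, and let $\out(h)$ be the other one.

A crossing sequence is \emph{outgoing} if it has odd length and is at boundary $n$, or has even length and is at boundary $0$. It is \emph{final} if moreover its length is $k$. If $u$ is outgoing and not final, the head turns around. The next crossing sequence at that boundary is then $u^+$, obtained by repeating the last state of $u$.

The \emph{volume} of a game is the number of positions that occur in plays. Let $R$ be the set of positions and crossing sequences that occur in plays, and let $R^\sigma$ be the set of those that occur in plays following a positional strategy $\sigma$.

\begin{lemma}\label{splice}
$R^\sigma$ is the least set with the following properties.
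\begin{itemize}
\item[(a)] It contains the empty position of every cell, and $(q_0)$ at boundary $0$.
\item[(b)] With a nonempty position $h$ it contains $\out(h)$. With an outgoing sequence $u$ that is not final it contains $u^+$.
\item[(c)] Suppose it contains a position $h$ of length $r-1<k$ and a sequence $uq$ at the boundary through which the head enters the cell of $h$ in round $r$, where $u$ is the trace of $h$ on that boundary. Then it contains the extension of $h$ by $(q,q',a')$ for every move $(q',a')$ that $\sigma$ permits in the resulting situation.
\end{itemize}
The same holds for $R$, with all moves permitted.
\end{lemma}

\begin{proof}
By induction along a play, every set with these properties contains $R^\sigma$. Clearly $R^\sigma$ satisfies (a) and (b). For (c), take a $\sigma$-play in which $h$ occurs and another in which $uq$ occurs. Copy the first play on the side of the boundary that contains the cell of $h$, and the second play on the other side. The two plays agree at this boundary in rounds $1,\dots,r-1$. So the head meets in every cell the same situation as in the copied play, until it passes the boundary in round $r$ in state $q$. Since $\sigma$ is positional, the combined play follows $\sigma$. It can be continued by any permitted move.
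\end{proof}

\subsection{The disjoint NP pairs and the main theorem}

For $k\in\{1,2,\dots\}\cup\{\infty\}$, let $A_k$ be the set of $(G,1^s)$ such that $G$ has depth at most $k$ and volume at most $s$, and Player I has a positional winning strategy in $G$. Define $B_k$ in the same way for Player II.

These sets are disjoint. They are in NP because Lemma~\ref{splice} computes $R$ and $R^\sigma$ in polynomial time, if we stop as soon as more than $s$ positions appear. A strategy $\sigma$ is winning if all final sequences in $R^\sigma$ end in a state that is good for its player.

The volume is at most $n(k+1)(|Q|^2|A|)^k$, so $s$ can be omitted when $k$ is constant. In general some bound is needed. Given many rounds, the head can test whether bits written by Player II satisfy a CNF, so checking a strategy becomes coNP-hard.

\begin{theorem}[Main Theorem]\label{main}
There are two polynomial time algorithms, independent of $k$, that reduce $(A_k,B_k)$ to $\Int(\LK_{k-1})$ and back, for every $k\in\{1,2,\dots\}\cup\{\infty\}$. In particular,
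\[
(A_\infty,B_\infty)\equiv\Int(\mathrm{Frege})\equiv\Can(\mathrm{Frege}).
\]
\end{theorem}

The two algorithms are given by Lemmas~\ref{pfg} and~\ref{gfp}. As they shift the depth by one, they apply also when the depth grows with the input. The last equivalence is (F2).

\section{Proofs from games}\label{s-pfg}

\begin{lemma}\label{pfg}
Given a game of depth $k$, one can construct CNFs $\Phi(\bar x)$, $\Psi(\bar y)$ and an $\LK_{k-1}$-refutation of $\Phi\wedge\Psi$ in time polynomial in the size and volume of the game. If Player I (Player II) has a positional winning strategy, then $\Phi$ (respectively $\Psi$) is satisfiable.
\end{lemma}

\subsection{The formula}

There is a variable $x_e$ for every $e\in R$. The clauses of $\Phi$ follow Lemma~\ref{splice}.
\begin{enumerate}
\item The clause $x_e$, for every $e$ listed in (a).
\item The clauses $x_h\to x_{\out(h)}$ and $x_u\to x_{u^+}$, as in (b).
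\item Let $h$ and $uq$ be as in (c), and let $h_1,\dots,h_p$ be the extensions of $h$ by all moves. If Player I owns the situation, we take $x_h\wedge x_{uq}\to\bigvee_jx_{h_j}$. Otherwise we take $x_h\wedge x_{uq}\to x_{h_j}$ for every $j$.
\item The clause $\neg x_u$, for every final $u$ whose last state is not in $W$.
\end{enumerate}
If $\sigma$ is a positional winning strategy of Player I, the characteristic function of $R^\sigma$ satisfies $\Phi$. The formula $\Psi$ is defined in the same way for Player II, with variables $y_e$.

\subsection{The refutation of the formula}

Write $\bar S(e)$ for $\{\neg x_e,\neg y_e\}$, and use commas for unions. Cuts on literals against $\Phi\wedge\Psi$ give two derived rules.
\begin{itemize}
\item[(R1)] In any sequent, $\bar S(\out(h))$ can be replaced by $\bar S(h)$, and $\bar S(u^+)$ by $\bar S(u)$. If $e$ is listed in (a), then $\bar S(e)$ can be deleted.
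\item[(R2)] In the notation of item 3, the sequents $\Gamma,\bar S(h_j)$ for $j\le p$ yield $\Gamma,\bar S(h),\bar S(uq)$.
\end{itemize}
For (R2), cut first against the $p$ clauses of the player who does not own the situation, and then against the single clause of the owner.

The \emph{children} of a crossing sequence $u$ are the sequences $uq\in R$ at the same boundary. By downward induction on the length $|u|$, define
\[
E(u)=x_u\wedge y_u\wedge\bigwedge_{u'\text{ child of }u}\neg E(u'),
\]
\[
C(u)=\{E(u') : u'\text{ child of }u\},\qquad N(u)=\bar S(u),C(u).
\]
The formula $E(u)$ has polynomial size and depth at most $k-|u|+1$. We use it only for $|u|\ge2$, so all formulas below have depth at most $k-1$. For such $u$ the sequent $E(u),N(u)$ is an axiom, and cuts against axioms replace $N(u)$ by $\neg E(u)$ in any sequent.

\paragraph{Step 1: passing through a cell.}
Let $h\in R$ be a nonempty position and let $u=\inn(h)$. For every child $v'$ of $\out(h)$ we derive
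\begin{equation}\label{star}
\bar S(h),\ \neg E(v'),\ C(u).
\end{equation}
We use downward induction on $|h|$. For $|h|=k$ there is nothing to prove.

The head re-enters a cell on the side where it left, so (c) applies to $h$ and $v'$. Let $h_1,\dots,h_p$ be the extensions. Then $\inn(h_j)=v'$, and $u_j=\out(h_j)$ is a child of $u$. The induction hypothesis gives $\bar S(h_j),\neg E(u''),C(v')$ for every child $u''$ of $u_j$. Cutting these sequents against the axiom $E(u_j),\bar S(u_j),C(u_j)$ and applying (R1), we get
\[
\bar S(h_j),\ E(u_j),\ C(v').
\]
Weaken $E(u_j)$ to $C(u)$. Now (R2) gives $\bar S(h),N(v'),C(u)$, and (\ref{star}) follows.

\paragraph{Step 2: the ends of the tape.}
We derive $N(u)$ for every outgoing $u\in R$, again by downward induction. If $u$ is final, one of $\neg x_u$ and $\neg y_u$ is an initial clause. Otherwise all children $u''$ of $u^+$ are outgoing, so we have $\neg E(u'')$ for each of them. Cutting against the axiom $E(u^+),N(u^+)$ and applying (R1) gives $E(u^+),\bar S(u)$. This is a subset of $N(u)$.

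\paragraph{Step 3: the contradiction.}
For $i=n,\dots,0$ we derive $N(u)$ for every $u\in R$ of length 1 at boundary $i$. Step 2 does this for $i=n$.

Let $u$ be at boundary $i-1$. Apply (c) to $u$ and the empty position of cell $i$, and let $h_1,\dots,h_p$ be the extensions. We already have $N(\out(h_j))$. Cutting it against the sequents (\ref{star}) for $h_j$ and applying (R1) gives $\bar S(h_j),C(u)$. Then (R2) and (R1) give $N(u)$.

In the end we have $N(u)$ for $u=(q_0)$ at boundary 0. The children of this $u$ are outgoing, so Step 2 lets us cut away $C(u)$. Finally (R1) deletes $\bar S(u)$.

Each sequent in Steps 1--3 is derived once, and there are polynomially many of them. This proves Lemma~\ref{pfg}.\qed

\section{Games from proofs}\label{s-gfp}

\begin{lemma}\label{gfp}
Given an $\LK_d$-refutation of $\phi(\bar x)\wedge\psi(\bar y)$, one can construct in polynomial time a game of depth $d+1$ and of polynomial volume in which an honest player always wins. The polynomials do not depend on $d$. The only choices in the game are made in round 1, where some cells ask a player for the value of a variable determined by the cell.
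\end{lemma}

In particular, an honest strategy is positional.

\begin{proof}
List the sequents as $\Gamma_1=\emptyset,\Gamma_2,\dots$ so that premises come after their conclusions. Each $\Gamma_t$ gets a \emph{test formula}. For a cut it is the cut formula. For an axiom it is the variable $p$ or the conjunction $F$ in the definition of the axiom. For an initial clause it is the disjunction of its literals. The tape has one block for each $t$, with one cell for each node of the test formula, in postfix order.

\paragraph{Evaluating a block.}
A leaf is evaluated by asking the owner for the value of its variable. The children of an inner node are evaluated from left to right, until one of them decides the node or none is left. The node gets the value of the child evaluated last. Its cell records this value and the index of that child. One pass suffices for this. The state holds the next cell at which something has to be done, together with the last evaluated node and its value.

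An evaluated node \emph{confirms} $G$ if its subformula is $G$ and its value is 1, or its subformula is $\neg G$ and its value is 0. If a node confirms a conjunction, then its $j$th child confirms the $j$th conjunct, for every $j$. If it confirms a disjunction, then its recorded child confirms the corresponding disjunct.

\paragraph{The first round.}
The head starts with block 1 and maintains the following invariant.
\begin{quote}
When it starts to evaluate block $t$, then for each $G\in\Gamma_t$ the root of an earlier block confirms $\neg G$.
\end{quote}
Suppose $\Gamma_t$ is obtained by a cut on $F$. If $F$ gets value 0, the head skips to the block of the premise contained in $\Gamma_t\cup\{F\}$. If $F$ gets value 1, it skips to the block of the other premise. This preserves the invariant, so the head arrives at an axiom or an initial clause.

If it is an initial clause and gets value 0, its owner loses. In every other case the root of the block or one of its children confirms some $G\in\Gamma_t$, as one sees by inspecting the axioms. The record of the root determines such a node $\beta$, and the head remembers $\beta$ and its value. If $G$ is a literal, then by the invariant its variable has been given two different values, and the owner loses. Once the loser is known, the state does not change any more.

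\paragraph{The later rounds.}
If $G$ is not a literal, then in round 2 the head finds the nearest root $\alpha$ to the left of $\beta$ that confirms $\neg G$. Exactly one of $\alpha$ and $\beta$ confirms a disjunction. The head reads the index $j$ recorded at that node when it passes it. At the end of the round it replaces $\alpha$ and $\beta$ by their $j$th children, which again confirm complementary formulas. Each further round repeats this step for the current pair.

Since $G$ has depth at most $d$, two leaves are reached by the end of round $d+1$. They confirm complementary literals, and the owner of the variable loses.

A player thus loses only if his own clause gets value 0, or if he gives two values to one variable. An honest player does neither.

\paragraph{The volume.}
There are polynomially many states and symbols, and the tape does not change after round 1. If the loser is known after round 1, the state stays constant. Otherwise the entire sequence of states in rounds $2,\dots,d+1$ is determined by the first pair $\alpha,\beta$, their values, and the leaf at which the descent ends. A position is determined by its cell, its first triple, its length and this sequence. Hence the volume is bounded by a polynomial independent of $d$.
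\end{proof}

This completes the proof of Theorem~\ref{main}. The monotone interpolation theorem \cite[Theorem 7.1]{Pud21} extends to all depths as well. In a \emph{game schema} the states are labeled by $0$, $1$ or variables $z_i$. An assignment to $\bar z$ turns the schema into a game, with $W$ the set of states whose label has value 1.

\begin{corollary}
Let $\bar z$ be the common variables of $\phi(\bar x,\bar z)$ and $\psi(\bar y,\bar z)$, occurring only positively in $\phi$ and only negatively in $\psi$. From an $\LK_d$-refutation of $\phi\wedge\psi$, with $d$ arbitrary, one can construct in polynomial time a schema of depth $d+1$ and polynomial volume with the following property. For every assignment $\bar a$ to $\bar z$, Player I has a positional winning strategy if $\phi(\bar x,\bar a)$ is satisfiable, and Player II has one if $\psi(\bar y,\bar a)$ is.
\end{corollary}

\begin{proof}
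As in \cite{Pud21}, replace $\neg z_i$ in $\psi$ by a new variable $z_i'$ and add the clauses $\neg z_i\vee\neg z_i'$. The old clauses follow by cuts. Give $\bar z$ to Player I and $\bar z'$ to Player II, and use the construction above. If $\neg z_i\vee\neg z_i'$ gets value 0, end in a state labeled $z_i$. In that case Player I has claimed $z_i=1$ and Player II has claimed $z'_i=1$. So $a_i=1$ if Player I is honest, and $a_i=0$ if Player II is honest.
\end{proof}

\section{A stronger result}\label{s-rule}

A \emph{rule} consists of finite sets $Q,A$, a state $q_0$, a set $W\subseteq Q$, and an owner and a nonempty set of moves for each pair $(q,a)$. Given a rule and a word $w\in A^*$ of length at least 2, let $G(w)$ be the game of depth $\lceil\log_2|w|\rceil$ that starts on $w$ and uses the rule in all cells and rounds. Positional strategies may still depend on the cell and the round.

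\begin{theorem}\label{rule}
There is a rule for which $\Can(\mathrm{Frege})$ is polynomially equivalent to the following pair: the words $w$ such that Player I has a positional winning strategy in $G(w)$, and the words $w$ such that Player II has one.
\end{theorem}

For every rule the volume of $G(w)$ is polynomial in $|w|$, so one reduction follows from Theorem~\ref{main}. For the other we use a variant of the Prover--Liar game of \cite{PB}.

\begin{lemma}\label{tree}
From a Frege refutation of size $s$ one can construct in polynomial time a list of formulas of height $O(\log s)$ and a decision tree $D$ of depth $O(\log s)$ with the following property. Give a bit to every occurrence of a variable in the list, and evaluate all nodes accordingly. Then $D$, by querying values of nodes, finds either a copy of an initial clause with value 0, or two occurrences of one variable with different bits.
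\end{lemma}

\begin{proof}
Apply (F3), and let the lines be $L_1,\dots,L_m$, where $L_m$ is $0$. The list consists of $H_0=1$ and the balanced conjunctions $H_t$ of $L_1,\dots,L_t$ for $t\le m$. The value of $H_m$ is 0. So binary search finds $t$ such that $H_{t-1}$ has value 1 and $H_t$ has value 0. All lines inside $H_{t-1}$ then have value 1. Descend in $H_t$ to a line $L_j$ of value 0.

If $L_j$ is an initial clause, we are done. Otherwise we find two copies of one formula with different values, as follows. If $j<t$, take the copies of $L_j$ in $H_{t-1}$ and $H_t$. If $j=t$, then $L_t$ follows by a rule schema from premises that have value 1 inside $H_{t-1}$. In these copies of the premises and of the conclusion, query the constantly many nodes that correspond to occurrences of schematic variables. By soundness, two occurrences of one schematic variable have different values.

Now descend in the two copies in parallel, always to corresponding children with different values. This ends at two occurrences of a variable.
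\end{proof}

\begin{proof}[Proof of Theorem~\ref{rule}]
By (F2) it suffices to reduce $\Int(\mathrm{Frege})$. Apply Lemma~\ref{tree}. Label each leaf of $D$ with a loser, namely the owner of the clause or variable found there. Leaves that cannot be reached are labeled arbitrarily.

Write the formulas between two endmarkers in postfix notation, replacing each variable by the name of its owner. For every vertex of $D$ insert a \emph{tag}. It consists of the string of answers leading to the vertex, one bit per cell, followed by a flag cell. The tag of an inner vertex is placed after the node it queries and before the next node. The tags of leaves are placed at the end, and their flags name the loser. The rule works in three stages, each using finitely many states and symbols.

\emph{Stage 1.} In round 1, each name of a player is replaced by a bit of his choice. No other choices are ever made. Bits and constants are marked \emph{ready}, and connectives are marked \emph{waiting}.

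\emph{Stage 2.} The head ignores tags and cells marked \emph{used}. The remaining cells are a postfix notation for the partially evaluated formulas. In a rightward round, consider each waiting connective that is directly preceded by as many ready cells as it has arguments. It receives its value and is marked \emph{new}. In the following leftward round, each new cell becomes ready and its arguments become used. All values stay on the tape. Two rounds evaluate one level of every formula. So after $O(\log s)$ rounds no cell is waiting, which the head can notice.

\emph{Stage 3.} The head runs $D$. After $j$ queries, the tags flagged as \emph{live} are those of the current vertex and its descendants, and their first $j$ bits are crossed out. Initially all tags are live.

In one rightward round the head finds the unique live tag that has no uncrossed bit. It remembers the value of the last node it has passed, so it learns the answer $b$, or else it reads the loser from the flag. It kills this tag. In the next rightward round it crosses out the first uncrossed bit of each tag, and kills the tag if that bit differs from $b$. Leftward rounds are idle. Once the loser is known, the state stays fixed.

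The three stages take $O(\log s)$ rounds. Pad the word with polynomially many blanks, so that $\lceil\log_2|w|\rceil$ rounds suffice. An honest player's bit depends only on the cell, and by Lemma~\ref{tree} he never loses.
\end{proof}

\begin{proposition}
If Theorem~\ref{rule} holds with $o(\log|w|)$ rounds in place of $\lceil\log_2|w|\rceil$, then $\Can(\mathrm{Frege})$ can be separated in time $2^{N^{o(1)}}$ on inputs of length $N$.
\end{proposition}

\begin{proof}
For a fixed rule and $k$ rounds, the formula $\Phi$ of Section~\ref{s-pfg} has $2^{O(k)}$ variables for each cell and boundary. Each clause involves only one cell and its two boundaries. So dynamic programming from left to right decides whether $\Phi$ is satisfiable in time $|w|^{O(1)}2^{2^{O(k)}}$. Since $\Phi\wedge\Psi$ is unsatisfiable, this separates the pair.
\end{proof}

\section{Extended Frege}\label{s-ef}

For EF the board is a tree of possibly exponential size, given by a directed acyclic graph. Strategies have to treat all copies of a node alike, much like the memoryless modular strategies of \cite{ALM}.

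\begin{definition}
A \emph{tree game} consists of a rooted directed acyclic graph with ordered children, an alphabet $A\supseteq\{0,1\}$, and a deterministic finite automaton called the \emph{referee}. Some childless nodes are \emph{inputs}, each owned by a player. Every other node $v$, with $j\ge0$ children, has a table $f_v:A^j\to A$.
\end{definition}

The game is played on two copies of the tree obtained by unfolding the graph. From left to right, every copy of an input is labeled with a bit by its owner. The other nodes are labeled according to the tables. Then a pebble is put on each of the two roots. In each step the referee sees, for each pebble, the node of the graph and the label. It either announces the winner, or changes its state and moves one pebble to a child.

A \emph{positional strategy} assigns a bit to each input of the player, to be used in all copies of that input.

\begin{theorem}\label{ef}
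The tree games in which Player I has a positional winning strategy, and those in which Player II has one, form a disjoint NP pair polynomially equivalent to $\Can(\mathrm{EF})$.
\end{theorem}

\begin{proof}
By (F2) we may work with $\Int(\mathrm{EF})$.

\emph{Checking a strategy.} For a positional strategy $\sigma$, let $V^\sigma(v)$ be the set of labels that a copy of $v$ can get in a $\sigma$-play. Disjoint subtrees are labeled independently, so these sets can be computed bottom-up.

A \emph{configuration} $c=(p,v,a,v',a')$ lists the state of the referee and what it sees. Suppose that in $c$ the referee moves the pebble on $v$, and let $v_1,\dots,v_j$ be the children of $v$. Each tuple $\bar a$ with $f_v(\bar a)=a$ determines a successor $c[\bar a]$. The other pebble is treated in the same way.

If $c$ occurs in a $\sigma$-play and $a_i\in V^\sigma(v_i)$ for all $i$, then $c[\bar a]$ also occurs in a $\sigma$-play. Indeed, relabel the subtrees strictly below the pebble so that the children get $\bar a$. No other label changes, and the referee has not yet seen these subtrees. Hence the reachable configurations can be computed in polynomial time, and the two sets are in NP. They are clearly disjoint.

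\emph{Proofs from games.} The CNF $\Phi$ has variables $x_{v,a}$ and $x_c$, and the following clauses:
\begin{itemize}
\item $x_{v,0}\vee x_{v,1}$ for inputs of Player I, and both $x_{v,0}$ and $x_{v,1}$ for inputs of Player II;
\item $\bigwedge_ix_{v_i,a_i}\to x_{v,f_v(\bar a)}$ for the other nodes;
\item $x_{r,a}\wedge x_{r,a'}\to x_{(p_0,r,a,r,a')}$, where $r$ is the root and $p_0$ the initial state;
\item $x_c\wedge\bigwedge_ix_{v_i,a_i}\to x_{c[\bar a]}$ for all successors;
\item $\neg x_c$ whenever the referee announces in $c$ that Player II wins.
\end{itemize}
By the previous paragraph, a positional winning strategy of Player I satisfies $\Phi$. Define $\Psi(\bar y)$ symmetrically.

Introduce extension variables $e_{v,a}$. For inputs let $e_{v,a}\leftrightarrow x_{v,a}\wedge y_{v,a}$. For the other nodes let
\[
e_{v,a}\leftrightarrow\bigvee_{f_v(\bar a)=a}\ \bigwedge_ie_{v_i,a_i}.
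\]
Going bottom-up, derive $\bigvee_ae_{v,a}$ and $e_{v,a}\to x_{v,a}\wedge y_{v,a}$. Next derive
\[
\neg(x_c\wedge y_c\wedge e_{v,a}\wedge e_{v',a'})\qquad\text{for all }c=(p,v,a,v',a'),
\]
by induction on the sum of the heights of $v$ and $v'$. If a winner is announced in $c$, this follows from a unit clause. If the pebble on $v$ moves, expand $e_{v,a}$. Each disjunct, together with the other three conjuncts, implies the conjunction already refuted for $c[\bar a]$. For the initial configurations we get a contradiction with $\bigvee_ae_{r,a}$. The refutation is constructed in polynomial time.

\emph{Games from proofs.} Let $L_1,\dots,L_m$ be an EF-refutation, with $L_m$ equal to $0$. Form a circuit with a gate for every subformula, identifying each extension variable with the gate of its definition. The inputs are the remaining variables. The label of a gate is its bit, followed by the bits of its children.

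Each $L_t$ is the conclusion of an instance of a schema. For an extension axiom we use the schema $P\leftrightarrow P$. For an initial clause we use the schema $P$ with no premises, which is the only unsound case. Add nodes $s_1,\dots,s_m$, where $s_m$ is the root. The children of $s_t$ are the constantly many gates substituted for the variables of the $t$th schema, and also $s_{t-1}$ if $t>1$. The label of $s_t$ lists the bits of these gates. It therefore gives a value to every subformula of the schema.

A \emph{view} is either a pebble on a gate, or a pebble on $s_t$ together with a subformula of the $t$th schema that the referee remembers. A view shows a formula, with all extension variables expanded, and has a value. From a view of a compound formula the referee can read off the values of the immediate subformulas, and these obey the truth table. It can also pass to a view of any immediate subformula, moving the pebble down if necessary.

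The referee maintains the following invariant. One pebble is on some $s_t$ where the conclusion has value 0, and the other is on some $s_{t'}$ with $t'\ge t$. This holds at the start. If $L_t$ is an initial clause, its owner loses. Otherwise, by soundness, some premise $L_j$ with $j<t$ has value 0 under the first pebble. The referee moves the second pebble down to $s_j$. If the conclusion has value 0 there, the pebbles exchange roles.

If it has value 1, the referee has two views of $L_j$ with different values. It descends in both, always to corresponding subformulas with different values, until it reaches a variable. The owner of this variable loses.

The referee needs polynomially many states. An honest strategy is positional and never loses.
\end{proof}

\section{Resolution over linear equations}\label{s-lin}

A line of $\RL$ \cite{IS} is a list $F$ of affine forms over $\F_2$, and it asserts that one of them equals 1. We identify a literal with the form that gives its truth value. The rules are semantic weakening and resolution, which derives $F\cup F'$ from $F\cup\{\ell\}$ and $F'\cup\{\ell+1\}$.

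Number the lines of a refutation so that $F_1$ is empty and premises come after their conclusions. For each $F_t$ that is not an initial clause, there are a form $\ell_t$ and premises $F_{t_0},F_{t_1}$ such that for $p=0,1$,
\begin{equation}\label{span}
\text{the span of $F_t\cup\{\ell_t+p\}$ contains either $1$ or all forms of $F_{t_p}$.}
\end{equation}
This holds because every common zero of $F_t\cup\{\ell_t+p\}$ is a zero of $F_{t_p}$. For a weakening we take $\ell_t=0$.

\begin{definition}
An \emph{affine game} is a rooted directed acyclic multigraph in which each edge $e$ carries an affine map $T_e:\F_2^d\to\F_2^d$ and each node other than a sink has an owner. A play starts at the root with $0$ in a register. The owner of the current node picks an outgoing edge $e$, and $T_e$ is applied to the register. At a sink, the first coordinate is the \emph{output}, and Player I wins if and only if it is 1.
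\end{definition}

A positional strategy picks one edge at each node of the player. It is \emph{rigid} if all plays that follow it and visit the same node arrive there with the same register. Let $\Win_I$ be the set of affine games in which Player I has a positional winning strategy, and $\Rig_I$ the set of those in which he has a rigid one. Define $\Win_{II}$ and $\Rig_{II}$ likewise.

All four sets are in NP. Given a positional strategy, compute in topological order the affine hull $U_v$ of the registers that are possible at each reachable node $v$, as in \cite{Karr}. It is the hull of the sets $T_e(U_u)$ over the permitted edges $e=(u,v)$. The strategy is winning if the output is correct on the hulls at the sinks. It is rigid if all hulls are points.

\begin{theorem}\label{lin}\
\begin{enumerate}
\item $(\Rig_I,\Rig_{II})\equiv\Int(\RL)$.
\item $(\Rig_I,\Win_{II})\equiv\Can(\RL)$.
\item $\Can(\mathrm{Frege})$ reduces to $(\Win_I,\Win_{II})$ in polynomial time, even to games on a path with double edges. There is a converse reduction in quasipolynomial time.
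\end{enumerate}
\end{theorem}

The rigid games of part 1 are related to the protocols with equality of \cite{Fol}. Part 3 is in the spirit of the relation between Frege proofs and noncommutative formulas in \cite{LTW}.

\subsection{Proofs from affine games}

We prove the reductions from left to right in parts 1 and 2. The CNF $\Phi$ has variables $r_v,r_e$ and vectors of variables $c_v,c_e$, for all nodes $v$ and edges $e$. It says the following.
\begin{itemize}
\item At the root, $r_v$ holds and $c_v=0$. At a sink, $r_v\to(c_v)_1=1$.
\item If Player I owns $v$, then $r_v\to\bigvee_er_e$, over the edges leaving $v$. If Player II owns $v$, then $r_v\to r_e$ for each such edge.
\item For $e=(v,w)$ we have $c_e=T_e(c_v)$, $r_e\to r_w$, and $r_e\to c_w=c_e$ coordinatewise.
\end{itemize}
The equations $c_e=T_e(c_v)$ are encoded with variables for partial sums, so they have short derivations. A rigid winning strategy of Player I satisfies $\Phi$: let $r$ mark what is reachable, and let $c_v$ be the register at $v$. Define $\Psi$ symmetrically, with primed variables.

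We use the following derived step. Suppose that a line $F$ follows semantically from a derived line $F'$ and equations $\ell_i=0$, each of which has been derived with side forms from $F$. Then we can weaken $F'$ to $F\cup\{\ell_i\}_i$ and resolve away the $\ell_i$.

For part 1, derive
\[
\neg r_v\vee\neg r'_v\vee c_v\ne c'_v
\]
for all $v$, starting from the sinks, where it is immediate. For $e=(v,w)$, the derived step turns the line for $w$ into $\neg r_e\vee\neg r'_e\vee c_v\ne c'_v$. These lines give the line for $v$ as in (R2). At the root we get a contradiction.

For part 2, suppose that Player II has a positional winning strategy, with hulls $U_v$. For all reachable $v$ derive
\[
\neg r_v\vee c_v\notin U_v,
\]
which is a line because $U_v$ is an affine subspace. At a sink it is a weakening of a clause. For a permitted edge $e=(v,w)$ we have $T_e(U_v)\subseteq U_w$, so the derived step gives $\neg r_e\vee c_v\notin U_v$. Resolving with the clauses of $v$ gives the line for $v$. At the root we get a contradiction. Thus $\Phi$ alone has a refutation whose size is bounded by a fixed polynomial $m$ in the size of the game, and we map the game to $(\Phi,1^m)$.

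\subsection{Affine games from proofs}

\paragraph{Part 1.}
Let a refutation of $\phi(\bar x)\wedge\psi(\bar y)$ be given. Split every form as $f=f'(\bar x)+f''(\bar y)$, with the constant term in $f'$. The \emph{share} of $f$ is the value of $f'$ on the assignment of Player I if he is honest, and the value of $f''$ on the assignment of Player II if he is honest. In either case the share is linear in $f$. The share of the constant form 1 is 1 in the first case and 0 in the second.

The game has a node for each line $F_t$, at which the register will hold the shares of the forms of $F_t$. Suppose $F_t$ is not initial. Player I announces a bit $a$, and then Player II announces a bit $b$. An honest player announces the share of $\ell_t$. Put $p=a+b$. Whichever player is honest, the share of $\ell_t+p$ is $b$. So the share of every form in the span in (\ref{span}) is a known affine function of the register. If the span contains 1, the game outputs the share of 1. Otherwise it loads the shares of $F_{t_p}$ and goes to that node.

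At an initial clause the owner names a literal $\lambda$ of it, and an honest owner names a true one. For a clause of $\phi$ the game outputs the share of $\lambda$. For a clause of $\psi$ it outputs the share of $\lambda$ plus $\lambda(0)+1$. In both cases the output is 1 if Player I is honest, and 0 if Player II is honest.

Give every output edge its own sink. Then an honest strategy is positional, rigid and winning.

\paragraph{Part 2.}
Let $(\phi,1^m)$ be given, where $\phi$ has $n$ variables. The register holds $\bar x\in\F_2^n$ and $\bar d=(d_0,\dots,d_m)$. Player I first writes $\bar x$, bit by bit. The play then enters the first of $m$ stages. A stage begins by setting $d_0=0$, and Player II chooses one of two actions.
\begin{itemize}
\item For $i=1,\dots,n$ in turn, he decides whether to ask about $x_i$. If he asks, Player I answers with a bit $a$, and $x_i+a$ is added to $d_0$. The node remembers the parity of the answers.
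\item He names a clause of $\phi$. Player I names a literal $\lambda$ in it, and $d_0$ becomes $\lambda(\bar x)+1$. The node remembers $\lambda$.
\end{itemize}
Player II then applies a linear map of his choice to $\bar d$. He spells it out in $O(m^2)$ steps, each of which adds one coordinate to another, erases a coordinate, or does nothing. Finally he jumps to a later stage, or stops with output $1+d_0$. Nodes also remember the stage and the step within it, so there are polynomially many.

Suppose $\phi$ is satisfiable. Player I writes a satisfying assignment, answers according to it, and names true literals. Then $\bar d$ is always 0, so this strategy is rigid and winning.

Suppose $\phi$ has a refutation of size at most $m$. We may assume that it uses only variables of $\phi$. Player II ensures that at the start of stage $t$ the coordinates $d_1,d_2,\dots$ are the values of the forms of $F_t$ at $\bar x$.

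If $F_t$ is not initial, he asks about the variables of $\ell_t$. Then $d_0=\ell_t(\bar x)+p$, for a bit $p$ determined by the node. By (\ref{span}) he can either make $d_0=1$ and stop, or load the values of $F_{t_p}$ and jump to stage $t_p$. If $F_t$ is an initial clause, he names it. He then adds the stored value $\lambda(\bar x)$ to $d_0$, obtains $d_0=1$ and stops. This strategy is positional and winning.

\subsection{Affine games and Frege systems}

We prove part 3. Apply Lemma~\ref{gfp} to an instance of $\Int(\LK_\infty)$, obtaining a game of some depth $k$. For cell $i$ and a bit $z$, define a matrix $M_i(z)$ indexed by the crossing sequences of length $k$ in $R$ at the two boundaries of the cell. Its entry $(u,v)$ is 1 if some position has traces $u,v$ and contains either no choice or the choice $z$.

Fix bits $z_1,\dots,z_n$. By induction on time, a chain $u_0,\dots,u_n$ with $M_i(z_i)_{u_{i-1},u_i}=1$ for all $i$ consists of the crossing sequences of the play with these choices. So there is exactly one such chain. Player I wins this play if and only if
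\[
\alpha^{\mathsf T}M_1(z_1)\cdots M_n(z_n)\,\omega=1 .
\]
Here $\alpha$ and $\omega$ are all-one vectors, except that final sequences ending outside $W$ get 0. Let the player who is asked at cell $i$, or Player I if nobody is, choose $z_i$. This is an affine game on a path, and honest strategies are positional and winning in it.

For the converse, we first put an arbitrary affine game on a path. The new register has a block in $\F_2^{1+d}$ for every node. Initially the block of the root is set to $(1,0)$ and the others are zero. Go through the non-sinks $v$ in topological order. The owner of $v$ picks an edge $e=(v,w)$. The block of $v$ is transformed by the linear map that sends each $(1,c)$ to $(1,T_e(c))$, added to the block of $w$, and erased. The output is the sum of the outputs in the blocks of the sinks. Only the block of the current node is nonzero, so positional winning strategies stay winning.

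Now let the path have $N$ steps. Let $\Phi$ describe a positional strategy of Player I and affine maps $\Pi_0,\dots,\Pi_N$ such that
\begin{itemize}
\item $\Pi_0(0)=0$, and the first coordinate of $\Pi_N$ is identically 1;
\item $\Pi_iT\Pi_{i-1}=T\Pi_{i-1}$ for every map $T$ that the strategy permits at step $i$.
\end{itemize}
With auxiliary variables this is a CNF of polynomial size. A winning strategy satisfies it if each $\Pi_i$ is an affine projection onto the hull $U_i$. Define $\Psi$ symmetrically.

Let $T_i$ be the map selected at step $i$ by the variables of its owner. Define $P_{i,j}=T_j\cdots T_{i+1}$ by repeatedly halving the interval $[0,N]$. The entries of these maps are formulas of quasipolynomial size. For the intervals that arise, derive $\Pi_jP_{i,j}\Pi_i=P_{i,j}\Pi_i$ by induction. If $P=P_{i,l}$ and $P'=P_{l,j}$ are the two halves, then
\[
\Pi_jP'P\Pi_i=\Pi_jP'\Pi_lP\Pi_i=P'\Pi_lP\Pi_i=P'P\Pi_i .
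\]
This uses only associativity of matrix multiplication, which has polynomial size Frege proofs by reordering a double sum. So $\Phi$ implies that the first coordinate of $P_{0,N}(0)$ is 1. In the same way $\Psi$ implies that it is 0. This is a quasipolynomial reduction to $\Int(\mathrm{Frege})$, and Theorem~\ref{lin} is proved.\qed

\section{Games of small depth}\label{s-lwe}

Let $q$ be a prime, let $a_1,\dots,a_m\in\Z_q^n$ and $b_1,\dots,b_m\in\Z_q$, and let $mB<\lfloor q/2\rfloor$. We write $|c|$ for the least absolute value of a representative of $c\in\Z_q$. The instance is \emph{close} if some $s\in\Z_q^n$ satisfies $|b_t-\langle a_t,s\rangle|\le B$ for all $t$. It is \emph{far} if some $r\in\{0,1\}^m$ satisfies $\sum_tr_ta_t=0$ and $\sum_tr_tb_t=\lfloor q/2\rfloor$.

\begin{theorem}\label{lwe}
Fix $k\ge2$ and put $\ell=\lceil n^{1/k}\rceil$. In time $(mq^\ell)^{O(1)}$ one can construct a game of depth $k$ in which Player I has a positional winning strategy if the instance is close, and Player II has one if it is far.
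\end{theorem}

\begin{proof}
Pad the vectors with zeros so that $n=\ell^k$. The tape has $m$ blocks. In round 1, in block $t$, Player II announces a bit $r_t$. Then, coordinate by coordinate, Player I announces $s^t\in\Z_q^n$ and Player II announces $u^t\in\Z_q^n$. The cells record these vectors and $\hat u^t=u^t+r_ta_t$.

The head makes the following checks, and the first failure decides the game. Player I loses if $|b_t-\langle a_t,s^t\rangle|>B$. Player II loses if $u^1\ne0$, $\hat u^m\ne0$, or $\sum_tr_tb_t\ne\lfloor q/2\rfloor$.

If no check fails, then for some $t<m$,
\begin{equation}\label{bad}
\langle\hat u^t,s^t\rangle\ne\langle u^{t+1},s^{t+1}\rangle .
\end{equation}
Otherwise the sum $\sum_tr_t\langle a_t,s^t\rangle=\sum_t(\langle\hat u^t,s^t\rangle-\langle u^t,s^t\rangle)$ would telescope to 0. This would give $|\sum_tr_tb_t|\le mB<\lfloor q/2\rfloor$.

Call an interval of coordinates \emph{bad} for $t$ if (\ref{bad}) holds with both inner products restricted to it. If a bad interval is split into $\ell$ equal parts, then one part is bad. The head can find such a part in one pass, in either direction, by carrying $\ell$ partial sums from one block to the other.

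In round 1 the head does this for the interval $[n]$ and each pair of consecutive blocks. It keeps the first $t$ and the first bad part that it finds. Each further round shortens the interval by a factor of $\ell$, so after round $k-1$ its length is $\ell$. In round $k$ the head carries the entries themselves. It finds a coordinate where $s^t$ and $s^{t+1}$ differ, and then Player I loses, or one where $\hat u^t$ and $u^{t+1}$ differ, and then Player II loses. A state holds $O(\ell)$ elements of $\Z_q$ and constantly many indices.

If the instance is close, Player I wins by playing $s^t=s$ for all $t$. If it is far, Player II wins by playing $r$ and $u^t=\sum_{i<t}r_ia_i$. These choices depend only on the cell.
\end{proof}

Consider the decision version of Learning with Errors (LWE) \cite{Reg}, with a prime $q\in[n^3,2n^3]$, with $m=2(n+1)\lceil\log_2q\rceil$ samples, and with discrete Gaussian noise of standard deviation $\sqrt n$. The task is to distinguish $b_t=\langle a_t,s\rangle+\text{noise}$ from uniform $b_t$, where the $a_t$ are uniform. The known algorithms take time $2^{\Omega(n)}$.

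\begin{corollary}\
\begin{enumerate}
\item If $\Can(\mathrm{Resolution})$ is separable in polynomial time, that is, if Resolution is weakly automatable, then LWE can be solved in time $2^{O(\sqrt n\log n)}$.
\item Suppose that LWE cannot be solved in time $2^{O(n^{1-\delta})}$ for any $\delta>0$. Then for fixed $k\ge2$ and $\varepsilon>0$, neither $(A_k,B_k)$ nor $\Can(\LK_{k-2})$ can be separated in time $2^{(\log N)^{k-\varepsilon}}$ on inputs of length $N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $B=n$. For large $n$ we have $mB<\lfloor q/2\rfloor$, and an LWE instance is close with probability $1-o(1)$. For a uniform instance, the vectors $\sum_tr_t(a_t,b_t)$ for nonzero $r\in\{0,1\}^m$ are uniform and pairwise independent. By Chebyshev's inequality, the instance fails to be far with probability at most $q^{n+1}/(2^m-1)=o(1)$.

Now apply a separating algorithm to the game of Theorem~\ref{lwe}, whose size and volume are $2^{O(n^{1/k}\log n)}$. By Theorem~\ref{main} and (F1), $(A_k,B_k)\equiv\Can(\LK_{k-2})$. Both claims follow.
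\end{proof}

Earlier, LWE was used in \cite{ACG} to rule out weak automatability of much stronger systems. For a related use of its subexponential hardness against weak models, in learning theory, see \cite{Var}.

\section{Open problems}

The bounds of Section~\ref{s-lwe} are conditional, and the third problem of \cite{Pud21} remains open.

\begin{problem}
Find an explicit partial monotone Boolean function that needs game schemas of depth 2 of superpolynomial size.
\end{problem}

Our conditional lower bounds are only quasipolynomial for each fixed depth.

\begin{problem}
Does a standard assumption imply that $(A_2,B_2)$ cannot be separated in quasipolynomial time?
\end{problem}

Part 3 of Theorem~\ref{lin} is the only one of our equivalences that is not polynomial.

\begin{problem}
Is $(\Win_I,\Win_{II})$ polynomially reducible to $\Can(\mathrm{Frege})$?
\end{problem}

\end{document}
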